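\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
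\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\free}{\mathrm{free}}

\begin{document}

\title{Fourier transforms on Banach--Colmez spaces and the local
Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that iterated Fourier transforms on Banach--Colmez spaces identify
representations of the Weil group of a local field $E$ with \'etale sheaves on
the stack of non-zero sections of $\cO(1/n)$. For banal coefficients, an
irreducible representation descends to the division algebra $\End(\cO(1/n))$
exactly when its dimension divides $n$. We deduce a purely local proof that
supercuspidal representations of $\GL_n(E)$ correspond bijectively to
irreducible $n$-dimensional representations of the Weil group.
\end{abstract}

\maketitle
\tableofcontents

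\section{Introduction}

Let $\mathbb{L}$ be a geometrically irreducible $\ell$-adic local system of rank
$n$ on a smooth projective curve over a finite field. Drinfeld \cite{Dr} and
Laumon \cite{Lau1} attach to $\mathbb{L}$, through $n-1$ successive Fourier
transforms, a sheaf on the stack of rank $n$ vector bundles equipped with a
section. The difficulty is to show that this sheaf does not depend on the
section. This was done in \cite{Dr} for $n=2$ and in \cite{FGV}, \cite{Gai} in
general, and it produces the automorphic sheaf of $\mathbb{L}$.

Now let $E$ be a non-archimedean local field with residue field $\F_q$ of
characteristic $p$, and let $\Lambda=\overline{\F}_\ell$ with $\ell\neq p$.
Ansch\"utz and Le Bras \cite{AL} defined a Fourier transform for Banach--Colmez
spaces in order to carry out this construction on the Fargues--Fontaine curve of
$E$, and expressed the hope that descent holds there too \cite[\S 3.5]{AL}. For
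$n=2$ they found that the rank of the first transform is the dimension of the
associated representation of the quaternion algebra, and predicted that the
transform \emph{is} this representation \cite[\S 4.3]{AL}.

The aim of this text is to prove descent for the stable bundle of degree one, in
every rank. This case turns out to contain the local Langlands bijection.

Let $D_n=\End(\cO(1/n))$, a central division algebra of degree $n$ over $E$. Let
$Y_n$ be the stack of pairs $(\cE,u)$, where $\cE$ is fiberwise isomorphic to
$\cO(1/n)$ and $u$ is a fiberwise non-zero section. Then $Y_1=\Div^1$, so that
sheaves on $Y_1$ are smooth representations of the Weil group $W_E$.

\begin{theorem}\label{thmA}
For every $n\geq 1$, the Fourier transform on the Banach--Colmez space of
$\cO(1/n)$ induces an exact equivalence $\Phi_n$ from \'etale sheaves of
$\Lambda$-modules on $Y_n$ to \'etale sheaves of $\Lambda$-modules on $Y_{n+1}$.
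In particular, all these categories are equivalent to the category of smooth
$\Lambda$-representations of $W_E$.
\end{theorem}

For a representation $\sigma$ of $W_E$, put
$$L_n(\sigma)=\Phi_{n-1}\cdots\Phi_1(\sigma).$$
A sheaf on $Y_n$ \emph{descends} if it is the pullback of a representation of
$D_n^\times$ along the map $Y_n\to[\ast/D_n^\times]$ which forgets the section.
Recall that $\ell$ is \emph{banal} (for $E$ and $n$) if it does not divide
$q(q-1)(q^2-1)\cdots(q^n-1)$. This holds for almost all $\ell$, and it implies
$\ell>n$.

\begin{theorem}\label{thmB}
Assume that $\ell$ is banal, and let $\sigma$ be an irreducible representation
of $W_E$. Then $L_n(\sigma)$ descends if and only if $\dim\sigma$ divides $n$.
The resulting map $\sigma\mapsto\rho_n(\sigma)$ is a bijection from the
irreducible representations of $W_E$ of dimension dividing $n$ to the
irreducible representations of $D_n^\times$.
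\end{theorem}

\begin{theorem}\label{thmC}
Assume that $\ell$ is banal, and let $\sigma$ be irreducible of dimension $n$.
The compactly supported cohomology of Drinfeld's space $\Omega^{n-1}$ with
coefficients in $\rho_n(\sigma)$ is concentrated in degree $n-1$, where it is
$$\pi(\sigma)\boxtimes(\sigma\otimes\nu).$$
Here $\pi(\sigma)$ is an irreducible supercuspidal representation of $\GL_n(E)$,
and $\nu$ is an unramified character independent of $\sigma$. The map
$\sigma\mapsto\pi(\sigma)$ is bijective.

The Fargues--Scholze parameter map is a bijection from the irreducible
supercuspidal representations of $\GL_n(E)$ to the irreducible $n$-dimensional
representations of $W_E$, both over $\Lambda$ and over $\Qlbar$.
\end{theorem}

The local Langlands correspondence for $\GL_n$ is a theorem of
Laumon--Rapoport--Stuhler \cite{LRS}, Harris--Taylor \cite{HT} and Henniart
\cite{Hen2}, with another proof by Scholze \cite{Sch1}. All these proofs are
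global. Fargues and Scholze \cite{FS} construct the parameter map locally, but
its bijectivity was known only by comparison with the global construction.
Local arguments had given the Jacquet--Langlands part of the cohomology of the
Lubin--Tate tower (Strauch \cite{Str}) and the concentration of its
supercuspidal part in the middle degree (Mieda \cite{Mie}).

What is new in Theorem \ref{thmC} is therefore the construction of $\pi(\sigma)$
from $\sigma$, and the fact that the proof is \emph{local}. None of our three
theorems uses automorphic forms, a trace formula, Shimura varieties or moduli of
global shtukas. Besides \cite{AL} and the excursion operators of \cite{FS}, the
inputs are local class field theory, ramification theory, Laumon's local Fourier
transform and basic representation theory of $\GL_n(E)$.

Theorem \ref{thmA} attaches to each irreducible representation $\rho$ of
$D_n^\times$ an irreducible representation $\sigma$ of $W_E$, injectively. The
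rest of the argument has three parts.
\begin{itemize}
\item The slope of $\sigma$ is bounded by the level of $\rho$
(\S\ref{sec-ram}). We prove this by computing Fourier transforms of discs.
\item The Fourier transforms compute the Bernstein--Zelevinsky derivatives of
the cohomology of the Drinfeld tower (\S\ref{sec-drinfeld}). This extends an
observation made in degree zero in \cite[\S 4.1]{AL}, and it shows that
$\dim\sigma$ divides $n$.
\item Surjectivity follows by counting (\S\ref{sec-count}). The plan is that of
Henniart's numerical correspondence \cite{Hen1}: Laumon's transform in
characteristic $p$, close fields, then cyclic descent. For the last step
Henniart uses the base change of Arthur and Clozel, which is global. We replace
it by an estimate for Shintani's norm map in a division algebra (Lemma
\ref{lem-norm}).
\end{itemize}

We do not treat bundles of degree other than one, nor descent for non-banal
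$\ell$. We also give no local proof that the bijection preserves
$\varepsilon$-factors of pairs; see Remark \ref{rem-classical}.

\subsection*{Notations and conventions}
We fix a uniformizer $\varpi$ of $E$ and a non-trivial smooth character
$\psi\colon E\to\Lambda^\times$. All v-stacks live over $\ast=\Spd\,k$, with
$k=\overline{\F}_q$. Functors between categories of sheaves are derived, and
representations are smooth.

The letter $C$ denotes a complete algebraically closed extension of $k$ with
value group $\mathbb{R}$, enlarged when needed. All our sheaves are
overconvergent, so over $C$ we argue with Berkovich spaces. In particular,
closed discs are compact.

On a division algebra over $E$, the valuation $v$ is normalized by
$v(\varpi)=1$. For an integer $s\geq1$ we put
$U_n^{>s}=\{g\in D_n: v(g-1)>s\}$. A representation of $W_E$ has slope $\leq s$
if it is trivial on the subgroup $I^{s+}$ of the inertia group $I$. Characters
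of $E^\times$ are viewed as sheaves on $Y_n$ by means of $\det\cE$. For $n=1$
this is local class field theory in the form given by Lubin and Tate.

\section{The Fourier transform in degree one}

In this section we prove Theorem \ref{thmA} and study the effect of $\Phi_n$ on
ramification. The prime $\ell\neq p$ is arbitrary.

\subsection{The stacks $Y_n$}
Let $V_n$ be the Banach--Colmez space of sections of $\cO(1/n)$, and let
$V_n^\vee$ be its dual, which parametrizes extensions of $\cO(1/n)$ by $\cO$. A
superscript $\circ$ means that the origin is removed. The space $V_n$ is the
universal cover of the formal $\cO_E$-module of dimension one and height $n$, so
that $V_n\cong\Spd\,k[[x^{1/p^\infty}]]$ \cite[Proposition II.2.5]{FS}. Thus
$V_{n,C}$ is an open unit disc, up to perfection.

We have $Y_n=[V_n^\circ/D_n^\times]$ and $V_n^\circ=\Spd\,F$ with $F=k((x))$.
Sheaves on $Y_n$ are therefore representations of a locally profinite group
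$\Gamma_n$, which is an extension of $D_n^\times$ by the absolute Galois group
$G_F$. One has $\Gamma_1=W_E$. The next lemma is the degree one case of the
identification in \cite[\S 3.5]{AL}.

\begin{lemma}\label{lem-ext}
Sending $(\cE,u)$ to the extension $0\to\cO\to\cE\to\cE/u\to0$ defines an
isomorphism $Y_{n+1}\cong[V_n^{\vee,\circ}/D_n^\times]$, compatible with
determinants.
\end{lemma}
\begin{proof}
We may check this at geometric points. A line subbundle of $\cO(1/(n+1))$ has
degree $\leq0$, so $u$ is saturated. The quotient has degree one and positive
slopes, so it is $\cO(1/n)$. The extension is non-split by stability.

Conversely, an extension of $\cO(1/n)$ by $\cO$ has degree one and non-negative
slopes, so it is $\cO(1/m)\oplus\cO^{n+1-m}$ for some $m$. The map
$\cO(1/m)\to\cO(1/n)$ is non-zero, whence $m\geq n$. If $m=n$, this map is an
isomorphism and the extension splits.
\end{proof}

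\subsection{An equivalence of categories}
Write $V=V_n$ and $G=D_n^\times$. On both $[V/G]$ and $[V^\vee/G]$, we denote by
$f$ the projection to $[\ast/G]$, by $i$ the zero section and by $j$ its
complement. Let $\cL_\psi$ be the rank one local system defined by $\psi$ and
the pairing $V\times V^\vee\to[\ast/E]$. Set
$$\cF(A)=\mathrm{pr}_{V^\vee,!}(\mathrm{pr}_V^*A\otimes\cL_\psi)[1],\qquad
\cF'(B)=\mathrm{pr}_{V,!}(\mathrm{pr}_{V^\vee}^*B\otimes\cL_{\psi^{-1}})[1].$$

By \cite[\S 3.4]{AL}, these functors are equivalences, and both composites are
the twist by the character $\kappa=\kappa_n$ of $G$ on $H^2_c(V_C,\Lambda)$. This
character is unramified, since $\cO_{D_n}^\times$ acts by automorphisms of a
disc. For a complex $\rho$ on $[\ast/G]$ one has
\begin{equation}\label{eq-delta}
\cF(i_*\rho)=f^*\rho[1],\qquad \cF(f^*\rho)=i_*(\rho\otimes\kappa)[-1],
\end{equation}
and likewise for $\cF'$.

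For $\xi\in V^\vee(C)$, let $\cL_\xi$ be the restriction of $\cL_\psi$ to
$V_C\times\{\xi\}$. It is a multiplicative local system on the group $V_C$, and
it is non-trivial for $\xi\neq0$ by \eqref{eq-delta}.

Using Lemma \ref{lem-ext}, we define functors
$$\Phi_n=j^*\cF j_!,\qquad \Psi_n=j^*\cF'j_!,\qquad
\Psi_n^0=j^*f^*i^*\cF'j_!.$$
The first goes from $Y_n$ to $Y_{n+1}$, and the other two from $Y_{n+1}$ to
$Y_n$. All three commute with twisting by characters of $E^\times$.

\begin{proof}[Proof of Theorem \ref{thmA}]
We first note that $f_*j_!=0$ on $[V/G]$. It suffices to see that
$R\Gamma([V/K],j_!A)=0$ for every open pro-$p$ subgroup $K\subset G$. Averaging
over $K$ makes this complex a direct summand of $R\Gamma(V,j_!A)$. The latter
vanishes because $R\Gamma(V,-)=i^*$ on $\Spd\,k[[x^{1/p^\infty}]]$, cf.\
\cite[\S 4.3]{AL} and \cite[Theorem IV.5.3]{FS}.

Hence $f_*=i^*$, and the image of $j_!$ consists of the objects $A$ with
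$R\Hom(f^*\rho,A)=0$ for all $\rho$. By \eqref{eq-delta}, $\cF$ maps this
category onto the category of objects $B$ with $R\Hom(i_*\rho,B)=0$ for all
$\rho$. This condition says that $i^!B=0$, so it describes the image of $j_*$.
Therefore $\Phi_n$ is an equivalence of derived categories.

It remains to prove that $\Phi_n$ is $t$-exact. For a sheaf $L$, the stalk of
$\Phi_nL$ at $\xi\neq0$ is $R\Gamma_c(V_C^\circ,L\otimes\cL_\xi)[1]$. We must
show that $H^0_c$ and $H^2_c$ vanish. This statement only involves $G_F$ and is
stable under filtered colimits. We may thus assume that $L$ is a
finite-dimensional representation of $\mathrm{Gal}(F'/F)$, with $F'/F$ finite.

The group $H^0_c$ vanishes because $V_C^\circ$ is connected and not compact. If
$H^2_c\neq0$, Poincar\'e duality makes $\cL_{-\xi}$ a quotient of $L$ on
$V_C^\circ$. It is then given by a character of $\mathrm{Gal}(F'/F)$. The
covering defined by $F'$ remains connected over every small punctured disc
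around the origin, and $\cL_{-\xi}$ is trivial on such a disc. So the character
is trivial, and $\cL_{-\xi}$ is trivial on $V_C$. This contradicts $\xi\neq0$.
\end{proof}

\begin{lemma}\label{lem-psi}
Let $L$ be an irreducible sheaf on $Y_n$, and let $M=\Phi_nL$.
\begin{enumerate}
\item If $L$ does not descend, then $\Psi_nM=L\otimes\kappa$ and $\Psi_n^0M=0$.
\item If $L$ descends to $\rho$, then $M=j^*f^*\rho$ and $\Psi_nM=L$. The
non-zero cohomology sheaves of $\Psi^0_nM$ are $L$ and $L\otimes\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), the restriction of $L$ to the normal subgroup $G_F$ is a sum of
non-trivial irreducible representations $L_1$. The complex
$R\Gamma_c(V_C^\circ,L_1)$ is dual, up to shift, to
$R\Gamma(V_C^\circ,L_1^\vee)=R\Gamma(G_F,L_1^\vee)$
\cite[Theorem 19.5]{Sch2}. This is zero, because $G_F$ is an extension of a
procyclic group by a pro-$p$ group. Hence $i^*\cF j_!L=0$, that is,
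$\cF j_!L=j_!M$, and we apply $\cF'$.

Case (2) follows from \eqref{eq-delta} and the triangle
$j_!j^*f^*\rho\to f^*\rho\to i_*\rho$, on $V$ and on $V^\vee$.
\end{proof}

\subsection{Ramification}\label{sec-ram}
Fix an integer $s\geq1$. For a point $x$ of $V_{n,C}$, put
$\lambda(x)=-\log|x|$. Then $\lambda(x-x')$, formed with the group law, is minus
the logarithm of the distance from $x$ to $x'$. Moreover
$\lambda(gx)=q^{nv(g)}\lambda(x)$ for $g\in D_n^\times$. For $x\in
V_n^\circ(C)$, consider the open disc
$$\D(x)=\{x':\lambda(x'-x)>q^{ns}\lambda(x)\}.$$
Its stabilizer in $D_n^\times$ is $U_n^{>s}$, and its other translates are
disjoint from it.

\begin{definition}
A sheaf on $Y_n$ has \emph{level $\leq s$} if it is constant on the open
substack $[\D(x)/U_n^{>s}]$ of $Y_{n,C}$.
\end{definition}

This does not depend on $x$, since $V_n^\circ$ has a single point. A
representation of $D_n^\times$ has level $\leq s$ if and only if it is trivial
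on $U_n^{>s}$. The definition is modelled on the description of ramification
groups by Abbes and Saito \cite{AS}.

\begin{lemma}\label{lem-level}
There is a closed normal pro-$p$ subgroup $\Gamma_n(s)\subset\Gamma_n$ such that
a sheaf $L$ has level $\leq s$ if and only if $\Gamma_n(s)$ acts trivially on
it, and such that
$$R\Gamma_c(\D(x),L)^{U_n^{>s}}=L^{\Gamma_n(s)}[-2].$$
Moreover $\Gamma_1(s)=I^{s+}$.
\end{lemma}
\begin{proof}
Let $F'/F$ be a finite Galois extension, with inverse Herbrand function
$h_{F'/F}$. The corresponding covering of $V_{n,C}^\circ$ is a map of punctured
discs given by a power series. The preimage of $\D(x)$ is therefore a finite
disjoint union of open discs. By the Newton polygon of this series, the one
through a point $y$ above $x$ is
$$\{y':|y'/y-1|<|y|^{h_{F'/F}(q^{ns}-1)}\}.$$
Choose such a disc compatibly for all $F'$, and let $\Gamma_n(s)$ be the
stabilizer of this system in $\Gamma_n$. It is the fundamental group of
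$[\D(x)/U_n^{>s}]$ acting on our sheaves. It is pro-$p$, because $U_n^{>s}$ is
pro-$p$ and tame coverings split over $\D(x)$. The formula follows, since an
open disc has compactly supported cohomology $\Lambda[-2]$. The subgroup is
normal, because the family of discs $\D(x)\subset V_n^\circ$ is defined over $k$
and is $D_n^\times$-equivariant.

For $n=1$, the field $F$ is the field of norms of the Lubin--Tate extension
$E_\infty/\breve E$, and $h_{E_\infty/\breve E}(s)=q^s-1$. Let $F'$ be the field
of norms of a finite extension $E'_\infty$ of $E_\infty$ which is Galois over
$\breve E$. By \cite[\S 3.3]{Win}, an element $\gamma\in I$ has image in
$\mathrm{Gal}(E'_\infty/\breve E)^{s+}$ if and only if
$$v_{F'}(\gamma y/y-1)>h_{E'_\infty/\breve E}(s)=h_{F'/F}(q^s-1)$$
for a uniformizer $y$ of $F'$. This is the condition for $\gamma$ to stabilize
the disc above.
\end{proof}

The stack $Y_{n+1}$ has two presentations, by $V_{n+1}$ and by $V_n^\vee$. The
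determinant allows us to compare them.

\begin{lemma}\label{lem-connected}
Let $Z\subset Y_{n,C}$ be a connected open substack on which the
$E^\times$-torsor $\det\cE$ becomes trivial modulo $1+\varpi^{s+1}\cO_E$. Then
every sheaf of level $\leq s$ is constant on $Z$.
\end{lemma}
\begin{proof}
Let $Z_0$ be a connected component of the preimage of $Z$ in $V_{n,C}^\circ$,
and let $H\subset D_n^\times$ be its stabilizer. Then $Z=[Z_0/H]$, and the
hypothesis gives $\Nrd(H)\subset1+\varpi^{s+1}\cO_E$.

Choose a classical point $x\in Z_0$. If $Z_0\not\subset\D(x)$, then $Z_0$
contains the unique boundary point of $\D(x)$. This is the Gauss point of the
closed disc of the same radius, so it is fixed by every $g$ with
$v(g-1)\geq s$. These elements then lie in $H$. But their reduced norms fill out
$1+\varpi^s\cO_E$, a contradiction. So $Z_0\subset\D(x)$, and therefore
$Z\subset[\D(x)/U_n^{>s}]$.
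\end{proof}

\begin{proposition}\label{prop-level}
Let $L$ be an irreducible sheaf on $Y_n$. If $\Phi_nL$ has level $\leq s$, then
so does $L$.
\end{proposition}
\begin{proof}
Write $V=V_n$ and $U=U_n^{>s}$. For $a>0$, the closed disc
$\Delta_a=\{\lambda\geq a\}$ is a subgroup of $V_C$. For a point $\xi$ of
$V_C^\vee$, let $\|\xi\|$ be the infimum of the numbers $a$ such that $\cL_\xi$
is trivial on $\Delta_a$. By compactness, $\cL_\xi$ is trivial on $\Delta_a$ if
and only if $\|\xi\|<a$, and this is an open condition on $\xi$. We have
$0<\|\xi\|<\infty$ for $\xi\neq0$, and
$$\|\xi+\xi'\|\leq\max(\|\xi\|,\|\xi'\|),\qquad
\|\xi\circ g\|=q^{-nv(g)}\|\xi\|\quad(g\in D_n^\times).$$
Fix $\xi\in V^{\vee,\circ}(C)$, and put
$$b=\|\xi\|,\qquad a=q^{-ns}b,\qquad\Delta=\Delta_a,\qquad
\Delta^\perp=\{\xi':\|\xi'\|<a\}.$$

A non-trivial multiplicative local system on a connected group has no
cohomology, by the usual translation argument. Hence
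$\cF(\Lambda_\Delta)=\Lambda_{\Delta^\perp}[1]$, where subscripts denote
extension by zero. By inversion,
\begin{equation}\label{eq-disc}
\cF'(\Lambda_{\Delta^\perp})=\Lambda_\Delta[-1].
\end{equation}
Taking the stalk at the origin gives
$R\Gamma_c(\Delta^\perp,\Lambda)=\Lambda[-2]$. In particular $\Delta^\perp$ is
connected.

The coset $\xi+\Delta^\perp$ does not contain the origin. Its stabilizer in
$D_n^\times$ is $U$, and its other translates are disjoint from it. Thus
$Z=[(\xi+\Delta^\perp)/U]$ is a connected open substack of $Y_{n+1,C}$. Since
$\Nrd(U)=1+\varpi^{s+1}\cO_E$, Lemma \ref{lem-connected} shows that $\Phi_nL$ is
constant on $Z$. As $\Phi_nL\neq0$, we get
\begin{equation}\label{eq-nonzero}
R\Gamma_c(\xi+\Delta^\perp,\Phi_nL)^U\neq0.
\end{equation}

We now compute this complex on $V$. Let $\cN$ be the $U$-equivariant complex
$\mathrm{pr}_{V,!}(\cL_\psi|_{V\times(\xi+\Delta^\perp)})[2]$. By
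\eqref{eq-disc}, its underlying complex is $\cL_\xi|_\Delta$ extended by zero.
By the projection formula, \eqref{eq-nonzero} says that
\begin{equation}\label{eq-nonzero2}
R\Gamma_c(\Delta^\circ,L\otimes\cN)^U\neq0.
\end{equation}

For $x\in\Delta$, the open disc $x+\{\lambda>b\}$ is $U$-stable, and $\cN$ is
constant on it. So $U$ acts on the sections of $\cN$ over this disc through a
character, which depends in a locally constant way on $x\in\Delta$. This
character is trivial for $x=0$, where $\cN$ has stalk
$H^2_c(\xi+\Delta^\perp,\Lambda)$. It is therefore trivial for all $x$. For
$x\in\Delta^\circ$ we have $\D(x)\subset x+\{\lambda>b\}$, so $\cN$ is
equivariantly trivial on $\D(x)$.

Consider
$$R=\{(x,x')\in\Delta^\circ\times\Delta^\circ:x'\in\D(x)\},$$
with $U$ acting on $x'$. The projection $(x,x')\mapsto x'$ is smooth and its
fibers are open discs. So, up to shift, the complex in \eqref{eq-nonzero2} is
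$R\Gamma_c(R,L\otimes\cN)^U$, with coefficients pulled back from $x'$. Using the
other projection, we find a point $x$ with $R\Gamma_c(\D(x),L)^U\neq0$. By Lemma
\ref{lem-level}, $L^{\Gamma_n(s)}\neq0$. Since $\Gamma_n(s)$ is normal and $L$
is irreducible, $\Gamma_n(s)$ acts trivially on $L$.
\end{proof}

\begin{corollary}\label{cor-slope}
For each irreducible representation $\rho$ of $D_n^\times$, there is a unique
irreducible representation $\sigma(\rho)$ of $W_E$ such that
$L_n(\sigma(\rho))$ is the pullback of $\rho$. The map $\rho\mapsto\sigma(\rho)$
is injective and commutes with twisting by characters. If $\rho$ is trivial on
$U_n^{>s}$, then $\sigma(\rho)$ has slope $\leq s$.
\end{corollary}
\begin{proof}
Combine Theorem \ref{thmA}, Proposition \ref{prop-level} and Lemma
\ref{lem-level}.
\end{proof}

\section{The cohomology of the Drinfeld tower}\label{sec-drinfeld}

In this section we compute the derivatives of the cohomology of the Drinfeld
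tower, and deduce that $\dim\sigma(\rho)$ divides $n$.

\subsection{Derivatives}
Let $\cM_n$ be the moduli space of tuples $(\cE,u_1,\dots,u_n)$, where $\cE$ is
fiberwise isomorphic to $\cO(1/n)$ and the $u_m$ are sections with
$u_1\wedge\dots\wedge u_n$ fiberwise non-zero. Taking determinants gives a map
$c\colon\cM_n\to Y_1=\Div^1$, whose geometric fibers are Drinfeld's space
$\Omega^{n-1}$.

The map $\cM_n\to Y_n$ given by $(\cE,u_1)$ is invariant under the mirabolic
subgroup
$$P_n=\GL_{n-1}(E)\ltimes N_n,\qquad N_n=\Hom(E^{n-1},E).$$
For a complex $M$ on $Y_n$, put
$$H_n(M)=c_!(M|_{\cM_n})[n-1].$$
This is a complex of representations of $P_n\times W_E$. If $M$ is the pullback
of an irreducible representation $\rho$ of $D_n^\times$, the action extends to
$\GL_n(E)$ and has a central character. We then write $H_n(\rho)$.

\begin{lemma}\label{lem-derivative}
For $n\geq2$ there are $P_{n-1}\times W_E$-equivariant isomorphisms
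$$H_n(M)_{N_n,\psi}\cong H_{n-1}(\Psi_{n-1}M),\qquad
H_n(M)_{N_n}\cong H_{n-1}(\Psi^0_{n-1}M),$$
up to twisting the action of $P_{n-1}$ by a power of $|\det|$.
\end{lemma}
\begin{proof}
Dividing by $u_1$ gives a map
$$\cM_n\to\cM_{n-1}\times_{[\ast/D_{n-1}^\times]}Y_n,$$
where $Y_n$ is presented as in Lemma \ref{lem-ext}. A point in a fiber of this
map is a splitting, over $\cO^{n-1}\subset\cE/u_1$, of the extension
$0\to\cO\to\cE\to\cE/u_1\to0$. So the map is an $N_n$-torsor. The $N_n$-coinvariants
of the compactly supported direct image of $\Lambda$ form the constant sheaf.

Pushing out the torsor along evaluation at the first basis vector gives the
$E$-torsor of lifts of the section $\bar u_2$ of $\cE/u_1$. This is the pairing
of $\bar u_2$ with the extension class. With the appropriate sign convention,
the $(N_n,\psi)$-coinvariants therefore form the sheaf $\cL_{\psi^{-1}}$. Both
formulas now follow by pushing forward to $\cM_{n-1}$, using base change and the
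projection formula.
\end{proof}

An \emph{iterated Jacquet module} of a representation of $P_n$ is obtained by
applying, for $m=n,\dots,2$ in turn, one of the exact functors $(-)_{N_m,\psi}$
or $(-)_{N_m}$. If only the twisted functors are used, we get the
\emph{Whittaker module}. We use the following facts from \cite{BZ} and
\cite[III.1]{Vig}. A non-zero representation of $P_n$ has a non-zero iterated
Jacquet module. A representation of $\GL_n(E)$ is cuspidal if and only if all
its iterated Jacquet modules other than the Whittaker module vanish. The
Whittaker module of an irreducible cuspidal representation has dimension one.

\begin{corollary}\label{cor-derivative}
Let $\sigma$ be an irreducible representation of $W_E$, and let
$H=H_n(L_n(\sigma))$.
\begin{enumerate}
\item The iterated Jacquet modules of $H^*(H)$ have finite length over $W_E$,
and their constituents are unramified twists of $\sigma$.
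\item Applying the twisted functors for $n,\dots,m+1$ to $H$ gives $H_m(M)$,
where $M$ is an unramified twist of $L_m(\sigma)$. In particular, the Whittaker
module of $H$ is an unramified twist of $\sigma$, placed in degree $0$.
\item Suppose that no $L_m(\sigma)$ with $m<n$ descends. Then the Whittaker
module is $\sigma\otimes\nu$ with $\nu=\kappa_1\cdots\kappa_{n-1}$, and the other
iterated Jacquet modules vanish.
\end{enumerate}
\end{corollary}
\begin{proof}
This follows from Lemmas \ref{lem-derivative} and \ref{lem-psi}, by induction on
$n$ and d\'evissage.
\end{proof}

\subsection{The dimension of $\sigma(\rho)$}
We recall what we need from \cite[Chapter IX]{FS}. Let $T$ be the Hecke operator
on $\Bun_n$ for which the stalk of $T(A)$ at $\cE'$ is the cohomology of $A$ on
the projective space of modifications $\cE'\subset\cE$ of length one, shifted by
$n-1$ and twisted by $(n-1)/2$. Let $T^\vee$ be the dual operator. The group
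$W_E$ acts on $T(A)$.

If $\End(A)=\Lambda$, there is a semisimple $n$-dimensional representation
$\phi_A$ of $W_E$ such that, for $\gamma\in W_E$, the composite
\begin{equation}\label{eq-excursion}
A\to T^\vee T(A)\xrightarrow{\ \gamma\ }T^\vee T(A)\to A
\end{equation}
is $\mathrm{tr}\,\phi_A(\gamma)$. Depending on conventions, $\phi_A$ is the
Fargues--Scholze parameter of $A$ or its contragredient. The operators
\eqref{eq-excursion} commute with Hecke operators. We regard representations of
$D_n^\times$ and $\GL_n(E)$ as sheaves on $\Bun_n$, by extension by zero from
the open strata of $\cO(1/n)$ and $\cO^n$.

\begin{proposition}\label{prop-divide}
Assume $\ell>n$, and let $\rho$ be an irreducible representation of
$D_n^\times$. Then $T(\rho)$ is $H_n(\rho)$ twisted by $(n-1)/2$, and every
constituent of $\phi_\rho$ is a constituent of one of its iterated Jacquet
modules. In particular, $\dim\sigma(\rho)$ divides $n$.
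\end{proposition}
\begin{proof}
A subsheaf of colength one in $\cO(1/n)$ has degree $0$ and no subbundle of
positive degree, so it is trivial. This gives the description of $T(\rho)$.

Let $\mathcal{S}$ be the finite set of irreducible representations of $W_E$
occurring in the iterated Jacquet modules of $H^*(T(\rho))$. Suppose that
$\phi_\rho$ has a constituent $\tau\notin\mathcal{S}$. By Jacobson's density
theorem, there is $z\in\Lambda[W_E]$ which acts as a rank one projector on
$\tau$, and by zero on $\mathcal{S}$ and on the other constituents of
$\phi_\rho$.

By Corollary \ref{cor-derivative}(1), a power of $z$ kills all the iterated
Jacquet modules. The image of this power in $H^*(T(\rho))$ then has no non-zero
iterated Jacquet module, so it vanishes. As $T(\rho)$ is bounded, some power
$z^m$ acts by zero on $T(\rho)$. Now \eqref{eq-excursion}, extended linearly,
gives $\mathrm{tr}\,\phi_\rho(z^m)=0$. But this trace is the multiplicity of
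$\tau$ in $\phi_\rho$, an integer between $1$ and $n<\ell$. This is a
contradiction.

Finally, all elements of $\mathcal{S}$ have dimension $\dim\sigma(\rho)$, and
$\phi_\rho$ has dimension $n$.
\end{proof}

Koshikawa \cite{Kos} used excursion operators in the opposite direction, to show
that the constituents of Hecke transforms come from the parameter.

\section{Counting representations}\label{sec-count}

In this section we prove Theorem \ref{thmB}. From now on, $\ell$ is banal.

\subsection{Masses}
Fix an integer $s\geq1$, and write $D=D_n$ and $U=U_n^{>s}$. Let
$\cA=\cA(E,n,s)$ be the set of irreducible representations of $D^\times$ trivial
on $U$. Let $\cG=\cG(E,n,s)$ be the set of irreducible representations of $W_E$
of dimension dividing $n$ and slope $\leq s$. Corollary \ref{cor-slope} and
Proposition \ref{prop-divide} give an injection
\begin{equation}\label{eq-injection}
\cA\hookrightarrow\cG,
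\end{equation}
which commutes with twisting by characters of slope $\leq s$. We have to show
that it is bijective.

The group $X$ of unramified characters acts on both sets, with stabilizers of
order dividing $n$. For an $X$-stable subset $S$ of either set, define its
\emph{mass}
$$\mu(S)=\sum_{y\in S/X}\frac{1}{|\mathrm{Stab}_X(y)|}.$$
If $S\subset\cA$ and if $z\in E^\times$ has valuation $a>0$ prime to $\ell$, then
\begin{equation}\label{eq-mass}
\#\{\rho\in S:\rho(z)=1\}=na\,\mu(S).
\end{equation}
Indeed, twisting by $\chi\in X$ multiplies $\rho(z)$ by $\chi(\varpi)^{na}$. In
particular $\mu(\cA)$ is finite. So \eqref{eq-injection} is bijective if and
only if $\mu(\cA)=\mu(\cG)$, a condition which does not involve $\psi$.

Let $E'/E$ be a cyclic extension, and let $\theta$ generate its Galois group. We
write $\cA'$ and $\cG'$ for the analogous sets over $E'$, and use the character
$\psi\circ\mathrm{Tr}_{E'/E}$. The automorphism $\theta$ acts on the
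Fargues--Fontaine curves of $E'$. It thus acts on the stacks $Y_m$ for $E'$, and
it preserves the Fourier kernels. Hence \emph{the injection
$\cA'\hookrightarrow\cG'$ commutes with $\theta$}. Here $\theta$ acts on the
division algebra through any $\theta$-semilinear automorphism; these all differ
by inner automorphisms.

We will use the following standard facts about a finite group $G$ of order prime
to $\ell$. They follow by comparing the two natural bases of the space of class
functions.
\begin{itemize}
\item[(a)] Let $w$ be an element of a larger group which normalizes $G$. The
number of irreducible representations fixed by $w$ is the number of $w$-stable
conjugacy classes. It is also the number of $G$-conjugacy classes in the coset
$Gw$.
\item[(b)] Let $\eta$ be a character of $G$ of prime order $r$. The number of
irreducible representations fixed by twisting by $\eta$ is the number of classes
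whose centralizer lies in $\ker\eta$. The number of the other irreducible
representations is $r$ times the number of classes on which $\eta$ takes a given
non-trivial value.
\end{itemize}

\subsection{The case of characteristic $p$}
The following count is due to Henniart \cite{Hen1}. We include the argument, to
make clear that nothing automorphic enters it.

\begin{lemma}\label{lem-henniart}
Let $E=\F_q((\varpi))$, and let $m\geq0$, $n\geq1$ be integers. The number
$a(n,m)$ of irreducible $\Qlbar$-representations of $I$ with finite image which
are fixed by Frobenius, of dimension dividing $n$ and of slope $\leq m/n$ is
$(q-1)q^m$.
\end{lemma}
\begin{proof}
For $m\geq1$, let $A(d,m)$ be the number of Frobenius-fixed irreducible
representations of $I$ with dimension $d$ and Swan conductor $m$. We use two
known results.

First, Laumon's local Fourier transform $\cF^{(0,\infty')}$ is an equivalence
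from all $\Qlbar$-representations of the Galois group to those with slopes $<1$.
It is compatible with extension of the residue field, and it changes the pair
(dimension, Swan conductor) from $(d,m)$ to $(d+m,m)$
\cite[Th\'eor\`eme 2.4.3]{Lau2}. Hence $A(d,m)=A(d+m,m)$.

Second, for rational $y>0$, the characters of $I^y/I^{y+}$ embed
$W_E$-equivariantly into the $k$-line $\mathfrak{m}^{-y}/\mathfrak{m}^{(-y)+}$,
where $\mathfrak{m}$ is the maximal ideal of a separable closure of $E$
\cite[\S 1]{Sai}.

Let $b$ be a prime not dividing $pdm$, and let $I'\subset I$ be the subgroup of
index $b$. For $y=m/(bd)$, the stabilizer in $I$ of a non-trivial character of
$I^y/I^{y+}$ lies in $I'$. So induction identifies the irreducible
representations of $I$ with invariants $(bd,m)$ with the $I/I'$-orbits of
irreducible representations of $I'$ with invariants $(d,m)$, and these orbits
are free. The number of Frobenius-stable orbits is the average, over the $b$
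Frobenius lifts in $W_E/I'$, of their numbers of fixed points. Each lift defines
a local field isomorphic to $E$. Hence $A(bd,m)=A(d,m)$.

Let $g=\gcd(d,m)$, and choose a large prime $b\equiv d/g$ modulo $m/g$. We obtain
$$A(d,m)=A(bg,m)=A(g,m).$$

Now put $g=\gcd(n,m)$. By the last formula, $a(n,m)-a(n,m-1)$ is the number of
Frobenius-fixed irreducible representations of dimension dividing $g$ whose
slope is the integer $y=m/g$. On such a representation, $I^y$ acts by one of the
at most $q-1$ non-trivial Frobenius-fixed characters of $I^y/I^{y+}$. By local
class field theory there are exactly $q-1$ of these, and they extend to $W_E$.
Twisting by these extensions and using the Hasse--Arf theorem, we get
$$a(n,m)-a(n,m-1)=(q-1)\,a(g,m-1).$$
Since $a(n,0)=q-1$ for all $n$, the lemma follows by induction on $m$.
\end{proof}

\begin{proposition}\label{prop-charp}
If $E$ has characteristic $p$, then \eqref{eq-injection} is bijective.
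\end{proposition}
\begin{proof}
We argue by induction on $n$, for all $E$ at once. Choose a uniformizer $\Pi$ of
$D$ which normalizes an unramified subfield of degree $n$ and satisfies
$\Pi^n=\varpi$.

We first consider the $X$-orbits with trivial stabilizer. In $\cG$, they
correspond to Frobenius-fixed irreducible representations of $I$. These lift to
characteristic $0$ by the Fong--Swan theorem, since finite quotients of $W_E$
are solvable. By Lemma \ref{lem-henniart}, there are at most $(q-1)q^{ns}$ such
orbits.

In $\cA$, they correspond to $\Pi$-fixed irreducible representations of
$\cO_D^\times/U$. By (a), their number is the number of
$\cO_D^\times$-conjugacy classes in $\Pi\cO_D^\times/U$. Every Eisenstein
polynomial $T^n+c_1T^{n-1}+\dots+c_n$ is the reduced characteristic polynomial
of an element $\gamma\in\Pi\cO_D^\times$. Multiplying $\gamma$ by an element of
$U$ changes $c_m$ by an element of valuation $>s+m/n$. So the class of $\gamma$
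determines $c_1,\dots,c_{n-1}$ modulo $\varpi^{s+1}$ and $c_n$ modulo
$\varpi^{s+2}$. This gives at least $(q-1)q^{ns}$ classes. Hence every element
of $\cG$ with trivial stabilizer is in the image.

Any other element of $\cG$ is fixed by some $\eta\in X$ of prime order $r$
dividing $n$. It suffices to show that $\mu(\cA^\eta)\geq\mu(\cG^\eta)$. Let
$E'\subset D$ be the unramified extension of degree $r$ normalized by $\Pi$, and
let $B$ be its centralizer. Then $B$ is the algebra $D_{n/r}$ for $E'$, and
conjugation by $\Pi$ induces a generator $\theta$ of $\mathrm{Gal}(E'/E)$. Put
$$G=D^\times/\varpi^\Z U,\qquad G'=B^\times/\varpi^\Z(U\cap B).$$

We have $D=\bigoplus_{m<r}B\Pi^m$, and non-zero elements of different summands
have different valuations. Suppose that $\gamma,\gamma'\in B^\times$ and
$h\gamma h^{-1}\in\gamma'U$. Then the component $h_m\Pi^m$ of $h$ of least
valuation satisfies the same relation. So $\gamma'$ is conjugate to
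$\theta^m\gamma$ in $G'$. If moreover $\gamma'=\gamma$ and the class of $\gamma$
in $G'$ is not $\theta$-stable, then $m=0$, and therefore $\eta(\Nrd\,h)=1$.

Thus the free $\theta$-orbits of classes of $G'$ inject into the set of classes
of $G$ with centralizer in $\ker\eta$. Let $\cA'=\cA(E',n/r,s)$, and let
$\cA'^{\,\free}$ be the subset of elements not fixed by $\theta$; similarly for
$\cG'$. By (a), (b) and \eqref{eq-mass},
$$n\,\mu(\cA^\eta)\geq\frac1r\cdot\frac nr\,\mu(\cA'^{\,\free}).$$

By induction and $\theta$-equivariance,
$\mu(\cA'^{\,\free})=\mu(\cG'^{\,\free})$. Finally, induction of representations
$\cG'^{\,\free}\to\cG^\eta$ is surjective and $r$-to-one, and the restriction of
unramified characters to $W_{E'}$ is surjective with kernel of order $r$. Hence
$\mu(\cG^\eta)=\mu(\cG'^{\,\free})/r^2$, and we are done.
\end{proof}

\subsection{Cyclic descent}
Assume that $E$ has characteristic $0$. Let $E'/E$ be cyclic of prime degree
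$r\neq\ell$, with ramification index $e$, and suppose that $\ell$ is banal for
$E'$. Let $\theta$ generate the Galois group, and let $\eta$ be a character of
$E^\times$ whose kernel is the group of norms. We consider two cases:
\begin{itemize}
\item $E'/E$ is unramified, and we put $\delta=0$;
\item $E'/E$ is totally ramified of degree $p$ with ramification break
$t\leq s$, and we put $\delta=(p-1)t/p$.
\end{itemize}
In both cases $s'=e(s-\delta)$ is a positive integer, and
$I_E^{s+}=I_{E'}^{s'+}$.

\begin{proposition}\label{prop-descent}
If \eqref{eq-injection} is bijective for $(E',n,s')$, then its image for
$(E,n,s)$ contains every $\sigma\in\cG$ with $\sigma\otimes\eta\not\cong\sigma$.
\end{proposition}
\begin{proof}
Let $\cG^\free$ and $\cA^\free$ be the subsets of elements not fixed by $\eta$.
Restriction $\cG^\free\to\cG'^{\,\theta}$ is surjective, and its fibers are the
orbits of $\eta$. Hence
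$$\mu(\cG^\free)=e\,\mu(\cG'^{\,\theta})=e\,\mu(\cA'^{\,\theta}).$$
It suffices to prove that $e\,\mu(\cA'^{\,\theta})\leq\mu(\cA^\free)$.

Embed $E'$ in $\cD=D_{nr}$, and let $B$ be its centralizer. Then $B$ is the
algebra $D_n$ for $E'$. Choose $w\in\cD^\times$ inducing $\theta$ on $E'$, and
put $U_B=\{u\in B:v(u-1)>s-\delta\}$. The elements of $\cA'$ are the irreducible
representations of $B^\times/U_B$. By (a) and \eqref{eq-mass}, the number of
$B^\times$-conjugacy classes in $B^\times w/\varpi^\Z U_B$ is
$ne\,\mu(\cA'^{\,\theta})$.

Let $y\in B^\times w$, and put $\gamma=y^r\in B^\times$ and $K=E(\gamma)$.
Conjugation by $y$ acts on the field $E'K$, trivially on $K$ and by $\theta$ on
$E'$. So $E'K=E'\otimes_EK$, and $[K:E]=[E'K:E']$ divides $n$. Thus $K$ embeds
in $D$, and $\gamma$ defines a conjugacy class $\cN y$ in $D^\times$.

We claim that $\eta(\Nrd\,\cN y)$ is independent of $y$ and different from $1$.
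If $y=bw$, then
$$\Nrd\,\cN y=\Nrd_B(\gamma)=N_{E'/E}(\Nrd_Bb)\,\Nrd_B(w^r),$$
which proves independence. Next, $\mathbb{A}=\bigoplus_{m<r}y^mE'K\subset\cD$ is
the cyclic $K$-algebra defined by $E'K/K$ and $\gamma$. It is a division
algebra, so $\eta(N_{K/E}\gamma)\neq1$. The centralizer of $K$ in $\cD$ is the
tensor product of $\mathbb{A}$ with a central simple $K$-algebra of degree
$n/[K:E]$. As this product is a division algebra over a local field, $n/[K:E]$
is prime to $r$. Since $\Nrd\,\cN y=N_{K/E}(\gamma)^{n/[K:E]}$, the claim
follows.

By (b) and \eqref{eq-mass}, the number of classes of $D^\times/\varpi^{r\Z}U$ on
which $\eta\circ\Nrd$ takes this value is $n\,\mu(\cA^\free)$. Note that
$\cN(\varpi y)=\varpi^r\cN y$. By Lemma \ref{lem-norm} below, representatives of
distinct classes in $B^\times w/\varpi^\Z U_B$ are sent by $\cN$ to distinct
classes of $D^\times/\varpi^{r\Z}U$. This gives the required inequality.
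\end{proof}

It remains to prove the estimate that we used.

\begin{lemma}\label{lem-norm}
Let $y,y'\in B^\times w$. If $\cN y$ and $\cN y'$ are conjugate in $D^\times/U$,
then there is $b\in B^\times$ with $b^{-1}y'b\in yU_B$.
\end{lemma}
\begin{proof}
Let $\gamma,K,\mathbb{A}$ and $\gamma',K',\mathbb{A}'$ be attached to $y$ and
$y'$ as above. Note that $v(y)=v(y')$. For an $E$-linear map $H$ between valued
spaces, put $v(H)=\min_{z\neq0}(v(Hz)-v(z))$. Elements of our algebras are
viewed as operators by left multiplication. We use freely that a
finite-dimensional normed space over a local field, or over a division algebra
over it, has an orthogonal basis containing any given non-zero vector.

\emph{Step 1.} Embed $K$ and $K'$ in $D$. By hypothesis there is $h\in D^\times$
with
$$v(\gamma'h-h\gamma)>v(h)+v(\gamma)+s.$$
Decompose the source of $h\colon D\to D$ into orthogonal left $K$-lines, and its
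target into orthogonal left $K'$-lines. Take a component of $h$ of valuation
$v(h)$, and choose generators of the two lines. We obtain a non-zero $E$-linear
map $\iota\colon K\to K'$ such that $\epsilon=\gamma'\iota-\iota\gamma$ satisfies
\begin{equation}\label{eq-iota}
v(\epsilon)>v(\iota)+r\,v(y)+s.
\end{equation}

\emph{Step 2.} There are $E$-bases $(a_l)$ and $(a_l^*)$ of $E'$, dual for the
trace, with $v(a_l)+v(a_l^*)\geq-\delta$. In the unramified case, take integral
bases. In the ramified case, take $a_l=\varpi'^{\,l}$ for $0\leq l<p$, where
$\varpi'$ is a uniformizer with Eisenstein polynomial $Q$. Then $a_l^*$ is the
coefficient of $T^l$ in $Q(T)/(T-\varpi')$, divided by $Q'(\varpi')$. This
coefficient has valuation $(p-1-l)/p$, and $v(Q'(\varpi'))=(p-1)(t+1)/p$. So
$v(a_l)+v(a_l^*)=-\delta$.

Define $H_0\colon\mathbb{A}\to\mathbb{A}'$ by
$$H_0(y^ma\,x)=y'^{\,m}a\,\iota(x)\qquad(0\leq m<r,\ a\in E',\ x\in K).$$
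This map is left $E'$-linear. It extends $\iota$, so $v(H_0)\leq v(\iota)$. The
operator $y'H_0-H_0y$ kills $y^max$ for $m<r-1$, and it sends $y^{r-1}ax$ to
$a\,\epsilon(x)$. In terms of the reduced trace of $\mathbb{A}$ over $K$, this
reads
$$(y'H_0-H_0y)(z)=\sum_la_l\,
\epsilon\bigl(\mathrm{Trd}_{\mathbb{A}/K}(a_l^*\,y^{1-r}z)\bigr).$$
The reduced trace does not decrease valuations. Using \eqref{eq-iota}, we get
\begin{equation}\label{eq-H}
v(y'H_0-H_0y)\geq v(\epsilon)-\delta-(r-1)v(y)>v(H_0)+v(y)+s-\delta.
\end{equation}
Compose $H_0$ with a left $\mathbb{A}$-linear orthogonal projection
$\cD\to\mathbb{A}$ and with the inclusion $\mathbb{A}'\subset\cD$. We obtain a
left $E'$-linear map $H\colon\cD\to\cD$ which satisfies the same inequality.

\emph{Step 3.} The isomorphism $\cD\otimes_E\cD^{\mathrm{op}}\to\End_E(\cD)$ is
an isometry for the tensor product norm. Indeed, it does not increase norms. It
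is injective on associated graded rings, because $\mathrm{gr}\,\cD$ is a graded
division algebra with center $\mathrm{gr}\,E$, so that
$\mathrm{gr}\,\cD\otimes_{\mathrm{gr}\,E}\mathrm{gr}\,\cD^{\mathrm{op}}$ is
graded simple.

Under this isomorphism, the left $E'$-linear maps form
$B\otimes_E\cD^{\mathrm{op}}$. Write $H=\sum b_l\otimes z_l$, where $(z_l)$ is an
orthogonal $E$-basis of $\cD^{\mathrm{op}}$. Then
$y'H-Hy=\sum(y'b_l-b_ly)\otimes z_l$. Choose $l$ with $v(H)=v(b_l)+v(z_l)$, and
put $b=b_l$. Then \eqref{eq-H} gives
$$v(y'b-by)>v(b)+v(y)+s-\delta.$$
This says that $y^{-1}b^{-1}y'b\in U_B$.
\end{proof}

\subsection{The case of characteristic $0$}

\begin{proof}[Proof of Theorem \ref{thmB}]
Every irreducible representation of $D_n^\times$ or $W_E$ has finite level or
slope. So it suffices to prove that \eqref{eq-injection} is bijective for all
$s$. By Proposition \ref{prop-charp}, we may assume that $E$ has characteristic
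$0$. Let $e_E$ be its absolute ramification index.

Suppose first that $s<e_E$. Then
$\cO_E/\varpi^{s+1}\cong\F_q[\varpi]/\varpi^{s+1}$. This ring determines
$\cO_D^\times/U$ with the action of $\Pi$, and hence $\mu(\cA)$. By Deligne's
theorem \cite{Del}, it also determines $W_E/I^{s+1}$ with its ramification
filtration, and hence $\mu(\cG)$. So both masses are the same as for
$\F_q((\varpi))$, and they are equal by Proposition \ref{prop-charp}.

Next we treat all fields with $q>n^2+1$, by induction on
$\lfloor 4s/e_E\rfloor$. We may assume $s\geq e_E$. Choose an integer $t$ prime
to $p$ with $e_E/2\leq t\leq e_E$. As $t$ is prime to $p$ and
$t<pe_E/(p-1)$, the group $(1+\varpi^t\cO_E)/(1+\varpi^{t+1}\cO_E)$ injects into
$E^\times/(E^\times)^p(1+\varpi^{t+1}\cO_E)$. So there are at least $q-1>n^2$
characters $\eta$ of order $p$ with break $t$.

A given $\sigma\in\cG$ is fixed by at most $n^2$ characters, since these embed
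in $\sigma\otimes\sigma^\vee$. So we can choose $\eta$ with
$\sigma\otimes\eta\not\cong\sigma$. The corresponding extension $E'$ has residue
field $\F_q$, and
$$\frac{s'}{e_{E'}}=\frac{s}{e_E}-\frac{(p-1)t}{p\,e_E}\leq\frac s{e_E}-\frac14.$$
By induction and Proposition \ref{prop-descent}, $\sigma$ is in the image.

Finally, let $q$ be arbitrary. Choose a prime $r>\ell$ with $q^r>n^2+1$, and let
$E'/E$ be unramified of degree $r$. The elements $q$ and $q^r$ have the same
order modulo $\ell$, so $\ell$ is banal for $E'$. As $r>n$, no element of $\cG$
is fixed by $\eta$. We conclude by the previous case and Proposition
\ref{prop-descent}.
\end{proof}

\section{Supercuspidal representations}

In this last section we prove Theorem \ref{thmC}. Since $\ell$ is banal,
irreducible cuspidal representations of $\GL_n(E)$ are supercuspidal. They are
projective and injective among representations with a given central character
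\cite[II.3]{Vig}. Likewise, a representation of $D_n^\times$ with a central
character is semisimple. Note that $\ell$ is also banal for every $m\leq n$.

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\sigma$ be irreducible of dimension $n$, and let $\rho=\rho_n(\sigma)$. By
Theorem \ref{thmB}, no $L_m(\sigma)$ with $m<n$ descends. By Corollary
\ref{cor-derivative}(3), the cohomology groups of $H_n(\rho)$ are cuspidal, so
they are direct sums of irreducible cuspidal representations. Each of these has
a one-dimensional Whittaker module. The Whittaker module of $H_n(\rho)$ is the
irreducible representation $\sigma\otimes\nu$ in degree $0$. Therefore
$$H_n(\rho)=\pi(\sigma)\boxtimes(\sigma\otimes\nu)$$
for a single irreducible cuspidal representation $\pi(\sigma)$.

By Proposition \ref{prop-divide}, $\phi_\rho$ is $\sigma\otimes\nu$ twisted by
$(n-1)/2$. As $\pi(\sigma)$ is a direct summand of $T(\rho)$, we have
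$\phi_{\pi(\sigma)}=\phi_\rho$. In particular $\sigma\mapsto\pi(\sigma)$ is
injective. It is surjective by Lemmas \ref{lem-occurs} and \ref{lem-old} below,
together with Theorem \ref{thmB}. This proves all the assertions over $\Lambda$.

We now pass to $\Qlbar$. Let $\tilde\sigma$ be an irreducible
$\Qlbar$-representation of $W_E$ of dimension $n$. A Sylow $\ell$-subgroup of
$\tilde\sigma(I)$ is cyclic, and a generator is conjugate to its $q$-th power.
So each eigenvalue of this generator is a $(q^m-1)$-th root of unity for some
$m\leq n$. By banality, $\tilde\sigma(I)$ has order prime to $\ell$. Together
with the Fong--Swan theorem, this shows that reduction modulo $\ell$ induces a
bijection between the orbits, under unramified twisting, of irreducible
$n$-dimensional representations over $\Qlbar$ and over $\Lambda$. This bijection
preserves stabilizers. The same statement holds for supercuspidal
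representations \cite[II.3, III.1, III.5]{Vig}.

The Fargues--Scholze map commutes with twisting and with reduction modulo $\ell$
\cite[Chapter IX]{FS}. So the parameter of an integral supercuspidal
$\Qlbar$-representation has irreducible reduction, and is itself irreducible.
The map is then bijective on orbits and preserves stabilizers, so it is
bijective.
\end{proof}

We used the following two lemmas. The first relies on Boyer's observation
\cite{Boy} that non-basic strata are parabolically induced.

\begin{lemma}\label{lem-occurs}
Every irreducible cuspidal representation $\pi$ of $\GL_n(E)$ is a subquotient
of $H^*(H_n(\rho))$ for some irreducible representation $\rho$ of $D_n^\times$.
\end{lemma}
\begin{proof}
Put $A=T^\vee(\pi)$. Since $n$ is invertible in $\Lambda$, $\pi$ is a direct
summand of $T(A)$. So $\pi$ occurs in $H^*(\mathbb{P}^{n-1},A)$, where
$\mathbb{P}^{n-1}$ parametrizes modifications $\cO^n\subset\cE$ of length one,
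that is, lines in a fiber of $\cO^n$. Stratify this space by the dimension $m$
of the smallest $E$-rational subspace containing the line. On the corresponding
stratum, $\cE\cong\cO(1/m)\oplus\cO^{n-m}$.

For $m<n$, the stratum is $\GL_n(E)\times^Q\Omega^{m-1}$, where $Q$ is the
stabilizer of $E^m$. The unipotent radical of $Q$ acts trivially on
$\Omega^{m-1}$. It acts on $\cE$ through the connected group
$\Hom(\cO^{n-m},\cO(1/m))$, which acts trivially on the stalks of $A$
\cite[Proposition V.2.2]{FS}. So the compactly supported cohomology of this
stratum is parabolically induced, and it has no cuspidal subquotient.

Hence $\pi$ occurs in the contribution of the open stratum $\Omega^{n-1}$. The
restriction of $A$ to $[\ast/D_n^\times]$ is bounded, and its cohomology groups
have a central character. They are thus direct sums of irreducible
representations, and the lemma follows.
\end{proof}

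\begin{lemma}\label{lem-old}
If $d=\dim\sigma(\rho)<n$, then $H^*(H_n(\rho))$ has no cuspidal subquotient.
\end{lemma}
\begin{proof}
Put $\sigma=\sigma(\rho)$ and $N=N_{d+1}$. By Theorem \ref{thmB}, $L_d(\sigma)$
descends. By Corollary \ref{cor-derivative}(2) and Lemma \ref{lem-psi}(2),
applying the twisted Jacquet functors for $n,\dots,d+2$ to $H_n(\rho)$ gives
$H_{d+1}(M)$, where $M$ is pulled back from an irreducible representation
$\rho'$ of $D_d^\times$ along $(\cE,u)\mapsto\cE/u$.

Over a point $\cO^d\subset\cE'$ of $\cM_d$, the fiber of $\cM_{d+1}$ consists of
the non-split extensions of $\cE'$ by $\cO$, with a splitting over $\cO^d$. This
is the complement of the closed subgroup $N=\Hom(\cO^d,\cO)$ in the affine line
$\Ext^1(\cE'/\cO^d,\cO)$, on which $N$ acts by translation. Excision gives a
$P_{d+1}$-equivariant map
$$C_c^\infty(N)\otimes H_d(\rho')\to H_{d+1}(M),$$
and $N$ acts trivially on the cohomology of its cone. Let
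$\tau=H^0(H_d(\rho'))$. Then the map
$$\alpha\colon C_c^\infty(N)\otimes\tau\to H^0(H_{d+1}(M))$$
is bijective on $(N,\psi)$-coinvariants.

Suppose that $\pi$ is an irreducible cuspidal subquotient of $H^*(H_n(\rho))$.
It is a direct summand. Its Whittaker module is non-zero, so it lies in degree
$0$. Applying the twisted Jacquet functors gives a direct summand $\pi'$ of
$H^0(H_{d+1}(M))$ with $\pi'_{N,\psi}\neq0$ and $\pi'_N=0$. The projection
$\beta\colon C_c^\infty(N)\otimes\tau\to\pi'$ of $\alpha$ is therefore non-zero.

Take $x\in\tau$ and a compact open subgroup $N_0\subset N$. Since $\pi'_N=0$,
the vector $\beta(1_{N_0}\otimes x)$ is killed by averaging over $zN_0$, for a
sufficiently large scalar $z\in E^\times$. So $\beta(1_{zN_0}\otimes x)=0$. The
center of $\GL_d(E)$ acts on $N$ by scalars and on $\tau$ by a character.
Translating by a central element, we get $\beta(1_{N_0}\otimes x)=0$. These
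vectors generate $C_c^\infty(N)\otimes\tau$ under $N$. Hence $\beta=0$, a
contradiction.
\end{proof}

\begin{remark}\label{rem-classical}
The cohomology of the Lubin--Tate and Drinfeld towers is known to realize the
classical correspondences; see \cite{HT}, \cite{Boy} and, modulo $\ell$,
\cite{Dat}. So, up to contragredients and an unramified twist independent of
$\sigma$, the representation $\pi(\sigma)$ is the classical local Langlands
correspondent of $\sigma$, and $\rho_n(\sigma)$ is its Jacquet--Langlands
transfer. For $n=2$ and banal $\ell$, this proves the prediction at the end of
\cite[\S 4.3]{AL}, and it explains why the rank computed there agrees with
Carayol's dimension formula. This comparison is the only statement in the
present text which depends on global automorphic methods.
\end{remark}

\end{document}
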